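\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\M}{\mathcal M}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ein}{Ein}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Black holes with large scalar hair]
{Rotating Black Holes with Large Scalar Hair and Normalized Choquard Ground States}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{83C57, 35Q76, 35J50}
\keywords{Einstein--Klein--Gordon equations; hairy black holes; normalized solutions}

\begin{abstract}
We construct stationary, axisymmetric, asymptotically flat black holes for the
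Einstein--Klein--Gordon system in which the scalar field carries a large part
of the mass. For every nonzero azimuthal number and every $q\in(0,1)$, we
obtain a family along which the share of the field in the total mass $M$ tends
to $q$, its share in the angular momentum $J$ tends to one, and $|J|/M^2$ tends
to infinity. Black holes dominated by their hair were found numerically by
Herdeiro and Radu, while the existence theorem of Chodosh and
Shlapentokh-Rothman concerns small perturbations of Kerr. The metric is
eliminated on the Riemannian Schwarzschild manifold, and the mass of the field
is treated as a Lagrange multiplier. The remaining equation is solved by a
constrained deformation near the compact set of normalized vortex ground states
of a Choquard equation. No uniqueness or nondegeneracy of these ground states
is needed.
\end{abstract}

\maketitle

\section{Introduction and main results}

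This paper concerns the Einstein--Klein--Gordon system
\begin{equation}\label{EKG}
\begin{gathered}
 \Ein(g)=T,\qquad \Box_g\Phi=\mu^2\Phi,\\
 T=\re(d\bar\Phi\otimes d\Phi)
 -\tfrac12\bigl(g^{-1}(d\bar\Phi,d\Phi)+\mu^2|\Phi|^2\bigr)g.
\end{gathered}
\end{equation}
Here $\Ein(g)$ is the Einstein tensor of a Lorentzian metric, $\Phi$ is a
complex field of mass $\mu>0$, and the factor $8\pi$ has been absorbed in
$\Phi$. Let $(r,\theta,\varphi)$ be polar coordinates of $x\in\R^3$. By a
\emph{black hole solution} we mean a smooth solution on $\R_t\times\{|x|>1\}$
with the following properties.
\begin{enumerate}
\item[(B1)] The fields $\partial_t,\partial_\varphi$ are Killing, the level
sets of $t$ are spacelike, and
\[
 \Phi=f(r,\theta)e^{i(m\varphi-\omega t)},\qquad
 m\in\mathbb Z\setminus\{0\},\quad\omega>0,\quad f\text{ real}.
\]
\item[(B2)] The pair $(g,\Phi)$ extends, as a solution, across a bifurcate
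Killing horizon at $r=1$. The horizon is generated by
$\partial_t+\Omega\partial_\varphi$, $\Omega=\omega/m$, and has surface gravity
$\kappa>0$.
\item[(B3)] As $r\to\infty$, $\partial^k(g-g_{\rm Mink})=O(r^{-1-k})$ and
$\partial^k\Phi$ decays exponentially, for every $k\ge0$.
\end{enumerate}
Let $M,J$ be the Komar mass and angular momentum at infinity, and let
$M_H,J_H$ be those of the horizon, whose area is denoted by $A_H$. By
\cite{BCH},
\begin{equation}\label{Komar}
\begin{gathered}
 M=M_H+M_\Phi,\qquad J=J_H+J_\Phi,\qquad
 M_H=\frac{\kappa A_H}{4\pi}+2\Omega J_H,\\
 M_\Phi=-\frac1{4\pi}\int\Ric^t{}_t\sqrt{-\det g}\,dx,\qquad
 J_\Phi=\frac1{8\pi}\int\Ric^t{}_\varphi\sqrt{-\det g}\,dx.
\end{gathered}
\end{equation}
The scaling $(g,\Phi,\mu)\mapsto(c^2g,\Phi,\mu/c)$ preserves \eqref{EKG} and
the ratios $M_\Phi/M$, $J_\Phi/J$ and $J/M^2$. A Kerr black hole has
$M_\Phi=J_\Phi=0$ and $|J|\le M^2$.

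Suppose that $\omega=\e$ is small, $\mu^2=\e^2+\lambda\e^4$, and
$\Phi\approx\e^2e^{-i\e t}u(\e^2x)$ outside a black hole of mass $1/2$.
Formally, $u$ then solves the Choquard equation with a Coulomb potential
\begin{equation}\label{Ch}
 -\Delta u-\frac{u}{|y|}+\lambda u=(I_2*|u|^2)u\quad\text{in }\R^3,
 \qquad \int_{\R^3}|u|^2\,dy=a,
\end{equation}
where $I_2(y)=1/(4\pi|y|)$ and $a/(4\pi)$ is the limit of $M_\Phi/M_H$.
Prescribing the amount of hair thus leads to a normalized problem. Its
\emph{ground states} are the constrained minimizers of the energy among the
functions $fe^{im\varphi}$ with $f$ real, axisymmetric and even in $y_3$.

Scalar hair is excluded when the field shares the symmetries of the metric
\cite{Bek}, and also in spherical symmetry \cite{PS}. On a Kerr background,
however, the Klein--Gordon equation has hydrogen-like modes \cite{Det}, which
become bound states when $\omega=m\Omega$; see Hod \cite{Hod} and, for a proof,
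Shlapentokh-Rothman \cite{SR}. Herdeiro and Radu \cite{HR1,HR2} continued these
states numerically to solutions of \eqref{EKG}. In their computations
$M_\Phi/M$ runs from $0$ to $1$, and the Kerr bound $|J|\le M^2$ can fail.

Chodosh and Shlapentokh-Rothman \cite{CSR} proved that hairy black holes exist.
Their solutions bifurcate from subextremal Kerr metrics and are obtained for
small amplitude of the field, so that $M_\Phi/M$ and $J_\Phi/J$ are close to
zero and $|J|<M^2$. To our knowledge, existence outside this regime has
remained open. In the absence of a horizon, spherical solutions of \eqref{EKG}
were constructed in \cite{BW}. Spherical Einstein--Dirac solitons were obtained
in \cite{RN,St} by perturbing Lieb's radial Choquard ground state \cite{Lieb}.
That method uses the nondegeneracy of the ground state. We know of no such
result for the vortex ground states of \eqref{Ch} with arbitrary $a$.

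To avoid nondegeneracy we use the main idea of Aikyn, Chen, Ruzhansky and Yang
\cite{ACRY}. They treat a perturbed normalized Choquard problem by a
constrained deformation confined to a tube around a compact set of limiting
ground states, in which the Lagrange multiplier keeps its sign. Localized
deformations of this kind were used earlier by Byeon and Jeanjean \cite{BJ}.
Our ground states are minimizers, so we deform a point instead of a path. The
multiplier determines $\mu$, and its sign is the bound-state condition
$\omega<\mu$.

Two further difficulties have to be overcome. First, the metric must be
eliminated, in the presence of a horizon and without losing the variational
structure, for fields that do not yet solve the Klein--Gordon equation. We add
a gauge-fixing term to the action, in the spirit of DeTurck \cite{DT}, and work
with complex metrics near the Riemannian Schwarzschild metric \cite{GH}.
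Complex metrics were used to construct black holes with negative cosmological
constant by Chru\'sciel, Delay and Klinger \cite{CDK}. Second, the reduced
functional is not defined on the energy space. We show that its gradient flow
for the energy norm nevertheless preserves a bound on four derivatives.

We prove the following theorem.

\begin{theorem}\label{Main}
Let $m\in\mathbb Z\setminus\{0\}$, $0<q<1$ and $a=4\pi q/(1-q)$. There are
$\e_0,C>0$ such that, for each $0<\e<\e_0$, system \eqref{EKG} has a black hole
solution $(g_\e,\Phi_\e)$ with azimuthal number $m$ and
\[
 \kappa=\tfrac12,\qquad\omega=\e,\qquad
 \mu^2=\e^2+\lambda_\e\e^4,\qquad C^{-1}\le\lambda_\e\le C.
\]
As $\e\to0$,
\begin{equation}\label{limits}
 M_H\to\frac12,\qquad\frac{M_\Phi}{M}\to q,\qquad\frac{J_\Phi}{J}\to1,
 \qquad\frac{\e J}{M^2}\to2mq(1-q).
\end{equation}
Every sequence $\e_n\to0$ has a subsequence along which
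$\e_n^{-2}\Phi_{\e_n}(0,\e_n^{-2}\,\cdot)$, extended by zero, converges in
$L^2(\R^3)$ to a ground state of \eqref{Ch}.
\end{theorem}

By scaling, such solutions exist for any given $\mu>0$. Hence the values of
$M_\Phi/M$ attained by black hole solutions accumulate at every point of
$[0,1]$, and no inequality $|J|\le CM^2$ holds for them. The solutions have
$\mu M$ small. We make no claim about the rest of the numerical family, about
continuity in $\e$, or about stability.

In Section~\ref{S2} we invert the linearized Einstein operator.
Section~\ref{S3} deals with \eqref{Ch}. The elimination of the metric and the
deformation are carried out in Section~\ref{S4}, and the proof of
Theorem~\ref{Main} is completed in Section~\ref{S5}.

\section{Preliminaries}\label{S2}

The numbers $m$ and $a$ are fixed. Constants do not depend on $\e$, except in
Lemma~\ref{decay}. On $\M=\R^2\times S^2$ we use the coordinate
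$z=\sqrt{r-1}\,e^{i\tau/2}$ in $\R^2$, with $\tau\in\R/4\pi\mathbb Z$, and polar
coordinates $(\theta,\psi)$ on $S^2$. The metric
\[
 g_0=F\,d\tau^2+F^{-1}dr^2+r^2(d\theta^2+\sin^2\theta\,d\psi^2),
 \qquad F=1-\frac1r,
\]
is analytic, complete and Ricci-flat. It has bounded geometry, and
$|\nabla^k\Rm|\le C_kr^{-3-k}$. On $\M$, the symbols $\nabla$, $\Delta$ and the
Sobolev spaces refer to $g_0$. We write $\partial$ and $\Delta_0$ for Euclidean
derivatives in the point $x\in\R^3$ with polar coordinates $(r,\theta,\psi)$.
Integrals over $\M$ are taken with respect to $d\mathrm{vol}_{g_0}/4\pi$. For
$\tau$-independent integrands they are Lebesgue integrals over $\{|x|>1\}$.
Tensors may be complex. The pairing $\langle\cdot,\cdot\rangle$ induced by $g_0$
is complex bilinear, and $|k|^2=\langle k,\bar k\rangle$.

\begin{definition}
A function on $\M$ is \emph{admissible} if it has the form
$f(r,\theta)e^{im\psi}$ with $f$ real and invariant under
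$\theta\mapsto\pi-\theta$. A symmetric $2$-tensor is \emph{admissible} if it is
invariant under translations of $\tau$ and $\psi$, under
$\theta\mapsto\pi-\theta$ and under $(\tau,\psi)\mapsto(-\tau,-\psi)$, and if
$\tau\mapsto-\tau$ transforms it into its complex conjugate.
\end{definition}

Thus the $\tau\psi$ component of an admissible tensor is imaginary, the
$\tau\tau$, $\psi\psi$, $rr$, $r\theta$, $\theta\theta$ components are real, and
the others vanish. On admissible tensors the pairing is real and nondegenerate.
The unknowns below are always admissible, and all spaces are real vector spaces.

Let $\dot H$ be the completion of the compactly supported smooth
$\tau$-invariant fields under $\|\nabla k\|_2$, and set
\[
 Y=\{k\in\dot H:\nabla k\in H^3\},\quad\|k\|_Y=\|\nabla k\|_{H^3},
 \qquad Z=H^2\cap\dot H^*.
\]
For functions and $0<\e<1$ we also use
\[
 \|v\|_\e^2=\|\nabla v\|_2^2+\e^4\|v\|_2^2,\qquad
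 \|v\|_{X_\e}=\|v\|_\e+\|\Delta v\|_{H^2}.
\]
The space $X_\e$ consists of the admissible functions in $H^4$. The norm dual
to $\|\cdot\|_\e$ is $\|\cdot\|_{\e,*}$.

\begin{lemma}\label{ineq}
For $k\in\dot H$,
\begin{equation}\label{Hardy}
 \|k/r\|_2+\|k\|_{L^4(r\le3)}+\|k\|_{L^6(r\ge2)}\le C\|\nabla k\|_2.
\end{equation}
Hence $L^{6/5}\cap L^2\subset\dot H^*$ and $\|k\|_{\dot H^*}\le C\|rk\|_2$. The
space $Y$ embeds in $L^6\cap C^{1,1/2}$, and its elements are multipliers of
$H^j$ for $0\le j\le3$. For admissible functions,
\begin{gather}
 \e\|v\|_3\le C\bigl(\e^2\|v\|_2\|\nabla v\|_2\bigr)^{1/2}+C\e\|\nabla v\|_2
 \le C\|v\|_\e,\label{L3}\\
 \|v\|_Y+\e^2\|v\|_{H^4}\le C\|v\|_{X_\e}.\label{high}
\end{gather}
\end{lemma}

\begin{proof}
By Kato's inequality it suffices to prove \eqref{Hardy} for real functions.
Integration by parts gives
\[
 \int_1^\infty k^2\,dr\le4\int_1^\infty(r-1)^2(\partial_rk)^2\,dr
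 \le4\int_1^\infty F(\partial_rk)^2r^2\,dr,
\]
which bounds the first term. After cutting off, the other two terms are bounded
by the Sobolev inequalities in dimensions four and three. The assertions about
$Y$ follow from the local embedding $H^4\subset C^{1,1/2}$ and the product
rules in $H^3$. Interpolation in \eqref{Hardy} gives \eqref{L3}. Finally,
$\nabla^*\nabla dv=-d\Delta v$, and elliptic estimates give \eqref{high}.
\end{proof}

Put $h^\dagger=h-\frac12(\tr h)g_0$; this is an involution. Let
$\delta=-\operatorname{div}$, $\beta h=\delta(h^\dagger)$, and let
$\Delta_L=\nabla^*\nabla-2\mathring{\Rm}$ be the Lichnerowicz operator. Since
$g_0$ is Ricci-flat, we have \cite[Chapter~1]{Besse}
\begin{equation}\label{Besse}
\begin{gathered}
 \Ric'(h)=\tfrac12\Delta_Lh-\delta^*\beta h,\qquad
 \beta(\mathcal L_\xi g_0)=\nabla^*\nabla\xi,\\
 \tr\Delta_Lh=-\Delta\tr h,\qquad\delta\Delta_Lh=\nabla^*\nabla\delta h.
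\end{gathered}
\end{equation}
Here primes denote linearizations at $g_0$. Consequently,
\[
 Lh:=\Ein'(h)+\beta^*\beta h=\tfrac12(\Delta_Lh)^\dagger.
\]
The next proof uses the gauge of Regge and Wheeler \cite{RW}.

\begin{lemma}\label{iso}
On admissible tensors, $L$ is an isomorphism from $\dot H$ onto $\dot H^*$ and
from $Y$ onto $Z$.
\end{lemma}

\begin{proof}
The operator $\nabla^*\nabla:\dot H\to\dot H^*$ is invertible, and the
curvature term is compact by \eqref{Hardy}. Elliptic estimates for $\nabla h$
give $\|h\|_Y\le C(\|Lh\|_{H^2}+\|\nabla h\|_2)$. It is therefore enough to show
that $h\in\dot H$ and $\Delta_Lh=0$ imply $h=0$.

Such an $h$ is smooth. By \eqref{Hardy} and interior estimates on dyadic annuli
of $\R^3$, $\nabla^kh=O(r^{-1/2-k})$. Then \eqref{Besse} and the maximum
principle give $\tr h=0$ and $\delta h=0$, so $\Ric'(h)=0$. The odd and even
parts of $h$ under $\tau\mapsto-\tau$ can be treated separately.

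The odd part is $2i\,w\,r^2\sin^2\theta\,d\tau\,d\psi$. The function $w$ is
smooth, vanishes at $r=1$, and is $O(r^{-3/2})$. The $\tau\psi$ equation reads
\[
 \partial_r(r^4\partial_rw)
 +\frac{r^2}{F\sin^3\theta}\,\partial_\theta(\sin^3\theta\,\partial_\theta w)=0.
\]
This is an elliptic equation on $(1,\infty)\times S^4$, and the maximum
principle gives $w=0$.

We project the even part onto the representation of $SO(3)$ of degree $\ell$.
The symmetries force $\ell$ to be even, and with $P=P_\ell(\cos\theta)$,
\[
 h=2P\bigl(\nu F\,d\tau^2+\alpha F^{-1}dr^2+\sigma r^2g_{S^2}\bigr)
 +2b\,dr\,dP+2c\,\nabla^2_{S^2}P.
\]
The five coefficients depend only on $r$, and in the rest of this proof a prime
on them denotes $d/dr$. If $b=c=0$, the $\tau\tau$ equation is
\begin{equation}\label{tt}
 \bigl(r(r-1)\nu'+\tfrac12(\nu-\alpha+2\sigma)\bigr)'=\ell(\ell+1)\nu.
\end{equation}

Let $\ell=0$. The equation $\Ric^\tau{}_\tau=\Ric^r{}_r$ says that
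$(r\sigma)'-\nu-\alpha$ is constant, and this constant is zero by the decay.
Since $\tr h=0$, we have $\nu+\alpha+2\sigma=0$, so $\sigma=\sigma_1r^{-3}$.
Smoothness at $r=1$ requires $\nu(1)=\alpha(1)=-\sigma_1$. Hence \eqref{tt}
integrates to
\[
 r^2(F\nu)'=r(r-1)\nu'+\nu=\sigma_1(1-2r^{-3}).
\]
As $F\nu$ vanishes at $1$ and at $\infty$, another integration gives
$\sigma_1/2=0$. Thus $h=0$.

Let $\ell\ge2$. The functions $b,c$ are smooth on $[1,\infty)$, with
$b=O(r^{1/2})$ and $c=O(r^{3/2})$, and each derivative gains a factor $r^{-1}$.
Define the smooth form
\[
 \xi=\xi_1P\,dr+c\,dP,\qquad\xi_1=b-c'+2c/r.
\]
Then $h-\mathcal L_\xi g_0$ is smooth, is $O(r^{-1/2})$, solves the linearized
equations, and has no $b$ and $c$ terms. Denote its coefficients again by
$\nu,\alpha,\sigma$. The trace-free angular equation gives $\alpha=-\nu$, and
the $r\theta$ equation is
\[
 (\nu+\sigma)'+\Bigl(\frac{F'}{2F}-\frac1r\Bigr)\nu
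 -\Bigl(\frac{F'}{2F}+\frac1r\Bigr)\alpha=0.
\]
Thus $(\nu+\sigma)'=-\nu/(r(r-1))$, and \eqref{tt} becomes
\[
 (r(r-1)\nu')'=\Bigl(\ell(\ell+1)+\frac1{r(r-1)}\Bigr)\nu.
\]
The indicial roots at $r=1$ are $\pm1$, so the bounded solution $\nu$ vanishes
there. It also vanishes at infinity, and the maximum principle gives $\nu=0$.
Then $\alpha=\sigma=0$, that is, $h=\mathcal L_\xi g_0$.

From $\tr h=0$ and $\beta h=0$ we now get $\delta\xi=0$ and $\delta d\xi=0$.
Since $d\xi=(c'-\xi_1)\,dr\wedge dP$, the radial component of the second
equation gives $\xi_1=c'$. Therefore $\xi=d(cP)$, and $cP$ is harmonic:
$(r(r-1)c')'=\ell(\ell+1)c$. The solutions regular at $r=1$ are the multiples
of $P_\ell(2r-1)$. Since $c=O(r^{3/2})$ and $\ell\ge2$, we conclude that $c=0$
and $h=0$.
\end{proof}

\section{The Newtonian problem}\label{S3}

\subsection{Compactness of ground states}

\begin{definition}
Let $S(a)$ be the set of $u=fe^{im\varphi}\in H^1(\R^3)$ with $\|u\|_2^2=a$ and
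$f$ real, axisymmetric and even in $y_3$. Put
\[
 D(u)=\int(I_2*|u|^2)|u|^2,\qquad
 E_0(u)=\frac12\int|\partial u|^2-\frac12\int\frac{|u|^2}{|y|}-\frac14D(u),
\]
and
\[
 e_a=\inf_{S(a)}E_0,\qquad\mathcal G_a=\{w\in S(a):E_0(w)=e_a\}.
\]
\end{definition}

The Hardy--Littlewood--Sobolev inequality \cite{LL} gives
\begin{equation}\label{HLS}
 D(u)\le C\bigl\||u|^2\bigr\|_{6/5}^2\le C\|u\|_2^2\|u\|_3^2.
\end{equation}

\begin{lemma}\label{compact}
We have $-\infty<e_a<0$, and every minimizing sequence has a subsequence that
converges in $H^1(\R^3)$. In particular, $\mathcal G_a$ is nonempty and compact.
\end{lemma}

\begin{proof}
By \eqref{HLS} and the Hardy and Sobolev inequalities, the negative terms of
$E_0$ are bounded by $C\|\partial u\|_2$ on $S(a)$. Hence $e_a>-\infty$, and
minimizing sequences are bounded. The dilations $s^{3/2}u(s\,\cdot)$ with $s$
small show that $e_a<0$. Let $u_n=f_ne^{im\varphi}$ be minimizing, with
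$u_n\to u$ weakly and almost everywhere. The Coulomb term is weakly continuous.

Suppose that $u=0$. Then $\liminf D(u_n)>0$, because $e_a<0$. Let $f_n^*$ be
the Steiner symmetrization of $|f_n|$ in $y_3$, and let
$u_n^*=f_n^*e^{im\varphi}\in S(a)$. Symmetrization preserves
$\int f_n^2/(y_1^2+y_2^2)$, does not increase $\|\partial f_n\|_2$, and does not
decrease $D$ \cite{LL}. Thus
\[
 e_a\le E_0(u_n^*)\le e_a-\frac12\int\frac{|u_n^*|^2}{|y|}+o(1),
\]
so $u_n^*\to0$ in $L^2_{\rm loc}$. On the other hand, $u_n^*\not\to0$ in
$L^{12/5}$ by \eqref{HLS}. By Lions' lemma \cite[Lemma~I.1]{Lions}, there are
unit cubes on which $\int|u_n^*|^2$ is bounded below. By axisymmetry they stay
at bounded distance from the axis. By monotonicity in $|y_3|$ they can be
centered on $\{y_3=0\}$. This is a contradiction, so $u\ne0$.

If $w\in S(b)$ and $0<b\le a$, the inequality $E_0(\sqrt{a/b}\,w)\ge e_a$ reads
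\[
 E_0(w)\ge\frac ba\,e_a+\frac14\Bigl(\frac ab-1\Bigr)D(w).
\]
We apply it to $u$ and to $u_n-u$. Since $D(u_n)=D(u)+D(u_n-u)+o(1)$ by
\cite[Lemma~2.4]{MVS}, and the quadratic terms split in the same way,
\[
 e_a\ge e_a+\frac14\Bigl(\frac a{\|u\|_2^2}-1\Bigr)D(u).
\]
Hence $\|u\|_2^2=a$. Then $u_n\to u$ in $L^2$ and $D(u_n)\to D(u)$. As
$E_0(u)\ge e_a$, the Dirichlet integrals converge as well.
\end{proof}

\subsection{The energy on the Schwarzschild background}

Let $S_\e(a)$ be the set of admissible $v\in H^1(\M)$ with $\e^4\|v\|_2^2=a$.
Extending $|v|$ by zero to $\{|x|\le1\}$ in the last term, set
\[
 E_\e(v)=\frac12\int|\nabla v|^2-\frac{\e^2}2\int\frac{|v|^2}r
 -\frac{\e^6}4D(v).
\]
Choose a smooth $\zeta_\e(r)\in[0,1]$ that vanishes for $r\le\e^{-1/2}$, equals
one for $r\ge\e^{-1}$, and satisfies $|\zeta_\e'|\le C/(r|\log\e|)$. Define
\[
 (T_\e w)(x)=\e\,\zeta_\e(r)\,w(\e^2x),\qquad
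 d_\e(v)=\min_{w\in\mathcal G_a}\|v-T_\e w\|_\e.
\]
Hardy's inequality gives $\|T_\e w\|_\e\le C\|w\|_{H^1}$. The sets
$\{d_\e<\rho\}$ are the tubes in which the deformation will take place.

\begin{lemma}\label{gap}
There is $R_a>0$ such that, for small $\e$, every $v\in S_\e(a)$ with
$E_\e(v)\le0$ satisfies $\|v\|_\e\le R_a$. For every $\rho>0$ there is
$\eta\in(0,|e_a|/4)$ such that, for small $\e$,
\[
 v\in S_\e(a),\quad E_\e(v)\le e_a+\eta\quad\Longrightarrow\quad d_\e(v)<\rho.
\]
\end{lemma}

\begin{proof}
By \eqref{Hardy}, \eqref{L3} and \eqref{HLS},
$E_\e(v)\ge(\frac12-C\e^2)\|\nabla v\|_2^2-C\|\nabla v\|_2$ on $S_\e(a)$. This
gives $R_a$.

For the second claim, let $\e=\e_n\to0$ and $v_n\in S_\e(a)$, with
$\limsup E_\e(v_n)\le e_a$. We must show that $d_\e(v_n)\to0$ along a
subsequence. Put $u_n(y)=\e^{-1}(\zeta_\e v_n)(\e^{-2}y)$. By \eqref{Hardy},
\[
 \|v_n\nabla\zeta_\e\|_2\to0,\qquad
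 \e^2\|v_n\|_{L^2(r\le1/\e)}+\e^2\int_{r\le1/\e}\frac{|v_n|^2}r\le C\e.
\]
With \eqref{L3}, this also gives
$\e^3\||v_n|^2\|_{L^{6/5}(r\le1/\e)}\le C\e$. Since $F\to1$ uniformly on the
support of $\zeta_\e$, we obtain $\|u_n\|_2^2\to a$ and
\[
 E_\e(v_n)=E_0(u_n)+\frac12\int(1-\zeta_\e^2)|\nabla v_n|^2+o(1).
\]
Therefore the last integral tends to zero, and $u_n$, once normalized, is a
minimizing sequence. By Lemma~\ref{compact}, a subsequence converges to some
$w\in\mathcal G_a$. As $T_\e u_n=\zeta_\e^2v_n$,
\[
 d_\e(v_n)\le\|(1-\zeta_\e^2)v_n\|_\e+C\|u_n-w\|_{H^1}\to0.\qedhere
\]
\end{proof}

\section{The relativistic problem}\label{S4}

\subsection{Twisted metrics and the action}

Put $\Omega=\e/m$. The spacetime will be recovered through the substitution
\begin{equation}\label{Wick}
 \tau=it,\qquad\psi=\varphi-\Omega t.
\end{equation}
The angle $\psi$ is adapted to the horizon, and $\varphi$ to infinity. To pass
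from one to the other, fix a smooth $\chi(r)\in[0,1]$ with $\chi=0$ for $r\le2$
and $\chi=1$ for $r\ge3$. For a covariant tensor $k$, let $k^\Omega$ be obtained
by replacing $d\psi$ with $d\psi-i\Omega\chi\,d\tau$. This operation is smooth,
has determinant one, and preserves admissibility. For small $h\in Y$ let
\[
 \hat g=g_0+h,\qquad g=\hat g^\Omega,\qquad j=\det(g_0^{-1}\hat g)^{1/2}>0.
\]
The curvature of the complex metric $g$ is defined by the usual formulas.
Algebraic and differential identities, such as the Bianchi identity, remain
valid.

Define the admissible tensor $\mathcal E_\Omega(h)$ by
\[
 \langle\mathcal E_\Omega(h),k\rangle=j\,\langle\Ein(g),k^\Omega\rangle_g.
\]
For $r\le2$ the twist is trivial. For $r\ge3$ it is a constant linear change of
the coordinates $(\tau,\psi)$, on which $\hat g$ does not depend. Hence
\begin{equation}\label{struct}
 \mathcal E_\Omega(h)=\Ein'(h)+h*\nabla^2h+\nabla h*\nabla h+\Rm*h*h
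 +\Omega\,\mathcal B(\Omega,h),
\end{equation}
where $\mathcal B$ is a second-order quasilinear operator, analytic in
$(\Omega,h)$, with coefficients supported in $\{2\le r\le3\}$. The symbol $*$
denotes contractions whose coefficients are analytic in $h$ and have bounded
covariant derivatives in the base point. Moving one derivative, we can write
$h*\nabla^2h=\nabla(h*\nabla h)+\nabla h*\nabla h$; in these terms the
coefficients depend only on $g_0$ and $h$. Derivatives of $H^3$ fields belong to
$Z$, and so do products of two $H^3$ fields. By Lemma~\ref{ineq},
$(\Omega,h)\mapsto\mathcal E_\Omega(h)$ is thus an analytic map from a
neighborhood of zero in $\R\times Y$ to $Z$.

On compactly supported smooth $h$, $\mathcal E_\Omega$ is the first variation of
$-\int\operatorname{Scal}(g)\,j$. Its derivative is therefore symmetric, and by
density it remains so on $Y$. It follows that $\mathcal E_\Omega$ is the first
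variation on $Y$ of
\[
 \mathcal H_\Omega(h)=\int_0^1\!\!\int\langle\mathcal E_\Omega(sh),h\rangle\,ds.
\]
The gauge-fixed action is
\[
 \mathcal S(h,\Phi)=\mathcal H_\Omega(h)+\frac12\int\langle\beta h,\beta h\rangle
 +\int\bigl(g^{-1}(d\bar\Phi,d\Phi)+\mu^2|\Phi|^2\bigr)j.
\]
For admissible $\Phi$,
\begin{equation}\label{untwist}
 g^{-1}(d\bar\Phi,d\Phi)
 =\hat g^{-1}(d\bar\Phi+\e\chi\bar\Phi\,d\tau,\ d\Phi-\e\chi\Phi\,d\tau),
\end{equation}
and this quantity is real. We now substitute
\begin{equation}\label{subst}
 h=\e K,\qquad\Phi=\e j^{-1/2}v,\qquad\mu^2=\e^2+\lambda\e^4.
\end{equation}
Because of the factor $j^{-1/2}$, the term containing $\lambda$ does not involve
the metric:
\begin{equation}\label{split}
 \frac{\mathcal S(h,\Phi)}{2\e^2}
 =\mathcal A_\e(K,v)+\frac\lambda2\,\e^4\|v\|_2^2,
\end{equation}
where $\mathcal A_\e$ is independent of $\lambda$. So $\lambda$ is the Lagrange
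multiplier of the constraint $v\in S_\e(a)$. Set
\[
 \Theta=\chi^2d\tau\otimes d\tau,\qquad W=\frac{\chi^2}F-1=\frac1r+O(r^{-2}).
\]
Derivatives with respect to $v$ are identified with functions through the real
$L^2$ product.

\begin{lemma}\label{expand}
Let $R>0$. For small $\e$ and $\|K\|_Y,\|v\|_{X_\e}\le R$,
\begin{align}
 2\partial_K\mathcal A_\e&=LK+\Sigma+\e^3|v|^2\Theta+\e P_\e(K,v),\label{EK}\\
 \partial_v\mathcal A_\e
 &=-\Delta v-\e^2Wv+\e^3\langle\Theta,K\rangle v+\e Q_\e(K,v).\label{Ev}
\end{align}
Here $\Sigma$ is a fixed smooth compactly supported tensor, odd under
$\tau\mapsto-\tau$. The maps $P_\e$ and $Q_\e$ are $C^1$ with values in $Z$ and
$H^2$, respectively, and
\[
 \|P_\e\|_Z+\|\partial_KP_\e\|_{Y\to Z}+\|Q_\e\|_{H^2}+\|Q_\e\|_{\e,*}\le C_R.
\]
\end{lemma}

\begin{proof}
The gravitational terms are given by \eqref{struct}, with
$\Sigma=\mathcal B(0,0)/m$. This tensor is odd because $\tau\mapsto-\tau$
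transforms $g_0^\Omega$ into $g_0^{-\Omega}$.

By \eqref{untwist}, the matter part of the integrand of $2\mathcal A_\e$ is
\[
 \hat g^{-1}\bigl(d\bar v-\tfrac12\bar v\,d\log j+\e\chi\bar v\,d\tau,\
 dv-\tfrac12v\,d\log j-\e\chi v\,d\tau\bigr)+\e^2|v|^2.
\]
Since $\langle d\tau,dv\rangle=0$, it equals
$|\nabla v|^2-\e^2W|v|^2+\e^3\langle\Theta,K\rangle|v|^2$ plus terms of the five
types
\[
 \e K\nabla v\nabla v,\quad\e v\nabla K\nabla v,\quad
 \e^2vv\nabla K\nabla K,\quad\e^2Kv\nabla v,\quad\e^4KKvv.
\]
We have omitted conjugations and the coefficients, which are power series in
$\e K$ and are bounded multipliers of $H^j$, $j\le3$. By Lemma~\ref{ineq},
$K$ and $v$ are bounded in $Y$, $\e v$ in $L^3$, and $\e^2v$ in $H^4$.

The variational derivatives of the first three types consist of derivatives of
bounded $H^3$ fields and products of two bounded $H^3$ fields, each multiplied
by at least one factor $\e$. They are $O(\e)$ in $H^2\cap\dot H^*$.

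The last two types contribute $\e^2v\nabla v$ and $\e^4Kvv$ to \eqref{EK}. These
are $O(\e^2)$ in $H^2$, and their $L^{6/5}$ norms are bounded by
\[
 \e^2\|v\|_3\|\nabla v\|_2+\e^4\|K\|_6\|v\|_3^2\le C_R\e.
\]
They contribute $\e^2\nabla(Kv)$, $\e^2K\nabla v$ and $\e^4KKv$ to \eqref{Ev}.
The first is $O(\e)$ in $H^2\cap\dot H^*$, because
$\|Kv\|_2\le\|K\|_6\|v\|_3$ gives $\e\|Kv\|_{H^3}\le C_R$. The other two are
$O(\e^2)$ in $H^2$. By \eqref{L3}, their pairing with a function $\phi$ is
bounded by
\[
 \bigl(\e^2\|K\|_6\|\nabla v\|_2+\e^4\|K\|_6^2\|v\|_3\bigr)\|\phi\|_3
 \le C_R\e\|\phi\|_\e.
\]
All these estimates are multilinear, so they also give the differentiability and
the bound on $\partial_KP_\e$.
\end{proof}

\subsection{Elimination of the metric}

From now on $R=R_a+2$, and $B_\e$ is the open ball of radius $R$ in $X_\e$.

\begin{lemma}\label{reduce}
For small $\e$ there is a $C^1$ map $K_\e:B_\e\to Y$ with $\|K_\e(v)\|_Y\le C$
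and $\partial_K\mathcal A_\e(K_\e(v),v)=0$. The functional
\[
 \mathcal I_\e(v)=\mathcal A_\e(K_\e(v),v)-\mathcal A_\e(K_\e(0),0)
\]
has a derivative $\mathcal I_\e'\in C^1(B_\e,H^2)$, and on $B_\e$
\begin{gather}
 \|\mathcal I_\e'(v)+\Delta v\|_{H^2}\le C\e,\label{smooth}\\
 |\mathcal I_\e(v)-E_\e(v)|+\|\mathcal I_\e'(v)-E_\e'(v)\|_{\e,*}
 \le C\e^{1/2}.\label{close}
\end{gather}
\end{lemma}

\begin{proof}
Put $\varrho=\e^3|v|^2$. Then
$\|\varrho\|_{6/5}\le\e^3\|v\|_2\|v\|_3\le C$ and $\|\varrho\|_{H^2}\le C\e$.
By Lemmas~\ref{iso} and~\ref{expand}, the map
\[
 K\longmapsto-L^{-1}\bigl(\Sigma+\varrho\Theta+\e P_\e(K,v)\bigr)
\]
is a contraction of a fixed ball of $Y$ when $\e$ is small. Its fixed point
$K_\e(v)$ is $C^1$ in $v$ by the implicit function theorem, and
$\mathcal I_\e'(v)=\partial_v\mathcal A_\e(K_\e(v),v)$. Since
$\|Wv\|_{H^2}\le C$ by \eqref{Hardy}, estimate \eqref{smooth} follows from
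\eqref{Ev} and \eqref{high}.

Extend $\varrho$ by zero to $\R^3$ and let $N=I_2*\varrho$. Then
\[
 \|\partial N\|_2\le C,\qquad\|\partial^2N\|_2\le C\e,\qquad
 \|N\|_\infty\le C\|\partial N\|_2^{1/2}\|\partial^2N\|_2^{1/2}\le C\e^{1/2}.
\]
On $\tau$-independent functions,
$\Delta=\Delta_0-r^{-1}\partial_r^2-r^{-2}\partial_r$. Also
$\nabla\Theta=O(r^{-2})$ and $\Delta_L\Theta=O(r^{-3})$. As
$L(2N\Theta^\dagger)=\Delta_L(N\Theta)$, Hardy's inequality in $\R^3$ gives
\[
 \bigl\|r\bigl(L(2N\Theta^\dagger)-\varrho\Theta\bigr)\bigr\|_2
 \le C\bigl(\|\partial^2N\|_2+\|r^{-1}\partial N\|_2+\|N\|_\infty\bigr)
 \le C\e^{1/2}.
\]
By Lemma~\ref{iso},
\[
 K_\e(v)=-L^{-1}\Sigma-2N\Theta^\dagger+O(\e^{1/2})\quad\text{in }\dot H.
\]
The tensor $L^{-1}\Sigma$ is odd in $\tau$, so
$\langle\Theta,L^{-1}\Sigma\rangle=0$. Moreover,
$2\langle\Theta,\Theta^\dagger\rangle=\chi^4F^{-2}=1+O(1/r)$, and $\Theta$ is
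supported in $\{r\ge2\}$. Hence \eqref{Hardy} yields
$\|\langle\Theta,K_\e(v)\rangle+N\|_6\le C\e^{1/2}$. Now
$E_\e'(v)=-\Delta v-\e^2v/r-\e^3Nv$, so by \eqref{Ev}
\[
 |(\mathcal I_\e'(v)-E_\e'(v))[\phi]|
 \le C\bigl(\e^2\|v/r\|_2\|\phi/r\|_2+\e^{7/2}\|v\|_3\|\phi\|_2+\e\|\phi\|_\e\bigr)
 \le C\e^{1/2}\|\phi\|_\e.
\]
Integration along the segment from $0$ to $v$ completes the proof of
\eqref{close}.
\end{proof}

\subsection{Constrained deformation near the ground-state set}

\begin{lemma}\label{flow}
For all small $\e$ there are $K\in Y$, $v_\e\in B_\e$ and $\lambda_\e\in\R$ such
that
\begin{equation}\label{crit}
 \partial_K\mathcal A_\e(K,v_\e)=0,\qquad
 \partial_v\mathcal A_\e(K,v_\e)+\lambda_\e\e^4v_\e=0,
\end{equation}
and
\[
 \|K\|_Y\le C,\qquad\frac{|e_a|}a\le\lambda_\e\le C,\qquad
 d_\e(v_\e)\to0\quad(\e\to0).
\]
\end{lemma}

\begin{proof}
Fix $\rho>0$ and take $\eta$ from Lemma~\ref{gap}. We find a solution with
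$d_\e\le\rho$ for all $\e<\e(\rho)$, with constants $C$ independent of $\rho$.
The lemma then follows by letting $\rho$ tend to zero slowly with $\e$.

Let $G=(-\Delta+\e^4)^{-1}$ and
$\mathcal O=\{v\in B_\e:\e^4\|v\|_2^2>a/2\}$. For $v\in\mathcal O$ put
\[
 n(v)=\e^4Gv,\qquad
 \lambda(v)=-\frac{(G\mathcal I_\e'(v),n(v))_\e}{\|n(v)\|_\e^2},\qquad
 \mathcal V(v)=G\mathcal I_\e'(v)+\lambda(v)n(v).
\]
Thus $\mathcal V$ is the constrained gradient of $\mathcal I_\e$ for the inner
product of $\|\cdot\|_\e$. It is a $C^1$ vector field on $\mathcal O$ with
values in $X_\e$. Since $(n(v),v)_\e>a/2$, we have $\|n(v)\|_\e\ge a/(2R)$.
Together with \eqref{close}, this gives
$|\lambda(v)|+\|\mathcal V(v)\|_\e\le C$. Furthermore,
\[
 (-\Delta+\e^4)\mathcal V(v)=\mathcal I_\e'(v)+\lambda(v)\e^4v.
\]
The right-hand side is bounded in $L^2$, so $\|\Delta\mathcal V(v)\|_2\le C$ and
$\e^4\|\mathcal V(v)\|_{H^2}\le C\e^2$. The same identity and \eqref{smooth} now
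give
\begin{equation}\label{damp}
 \|\Delta\mathcal V(v)-\Delta v\|_{H^2}\le C\e.
\end{equation}
In particular, $\mathcal V$ is bounded in $X_\e$.

By density, there is $w_0\in S(a)\cap C_c^\infty(\R^3\setminus\{0\})$ with
$E_0(w_0)<e_a+\eta/2$. For small $\e$, the function $v_0(x)=\e w_0(\e^2x)$
belongs to $S_\e(a)$ and satisfies $E_\e(v_0)\le E_0(w_0)$ and
$\|\Delta v_0\|_{H^2}\le1/2$. Let $v(s)$ be the maximal solution in $\mathcal O$
of
\[
 \dot v=-\mathcal V(v),\qquad v(0)=v_0.
\]
It remains in $S_\e(a)$, and
$\frac d{ds}\mathcal I_\e(v)=-\|\mathcal V(v)\|_\e^2$. By \eqref{close},
$E_\e(v(s))\le e_a+\eta$ if $\e$ is small. Lemma~\ref{gap} then gives
\[
 \|v(s)\|_\e\le R_a,\qquad d_\e(v(s))<\rho.
\]
By \eqref{damp}, $\frac d{ds}\Delta v=-\Delta v+O(\e)$ in $H^2$. Therefore
\[
 \|\Delta v(s)\|_{H^2}\le\tfrac12e^{-s}+C\e\le1.
\]
The trajectory stays in a closed subset of $X_\e$ contained in $\mathcal O$, and
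its speed is bounded. So it exists for all $s\ge0$.

Since $\mathcal I_\e$ is bounded on $B_\e$, there are points $v_n=v(s_n)$ with
$\|\mathcal V(v_n)\|_\e\to0$. We have $E_\e'(v)[v]\le2E_\e(v)$, and hence
\[
 a\lambda(v_n)=-\mathcal I_\e'(v_n)[v_n]+o(1)
 \ge-2(e_a+\eta)-C\e^{1/2}+o(1)\ge|e_a|
\]
for large $n$. With $\e$ fixed, pass to a subsequence such that
$\lambda(v_n)\to\lambda_\e$, $v_n\rightharpoonup v_\e$ in $H^4$, and
$K_\e(v_n)\rightharpoonup K$ in $Y$. Both sequences of fields converge in
$C^1_{\rm loc}$. Equations \eqref{crit} are differential equations of second
order, linear in the second derivatives, so they hold in the limit. The bounds
persist by weak lower semicontinuity. This includes $d_\e(v_\e)\le\rho$, because
$T_\e\mathcal G_a$ is compact.
\end{proof}

\section{Existence and the Newtonian limit}\label{S5}

Let $h$, $\Phi$ and $\mu$ be obtained from Lemma~\ref{flow} through
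\eqref{subst}. Then $\|h\|_Y\le C\e$ and $\mu>\e$.

\begin{lemma}\label{gauge}
For small $\e$, the pair $(g,\Phi)$ is smooth on $\M$, analytic on $\{r<2\}$,
and satisfies $\Ein(g)=T$ and $\Delta_g\Phi=\mu^2\Phi$.
\end{lemma}

\begin{proof}
By \eqref{split} and \eqref{crit}, $(h,\Phi)$ is a critical point of
$\mathcal S$ under admissible variations. The Euler--Lagrange expressions are
themselves admissible, so they vanish:
\begin{equation}\label{EL}
 \Delta_g\Phi=\mu^2\Phi,\qquad
 j\langle\Ein(g)-T,k^\Omega\rangle_g+\langle\beta^*\beta h,k\rangle=0
 \quad\text{for all }k.
\end{equation}
By \eqref{struct} and \eqref{untwist}, the principal part of this system is an
$O(\e)$ perturbation of that of $(\Delta,L)$. The system is therefore elliptic.
Since $h,\Phi\in C^{1,1/2}\cap H^4_{\rm loc}$, Schauder theory shows that they
are smooth. On $\{r<2\}$ the system is analytic, and smooth solutions of
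analytic elliptic systems are analytic \cite{Morrey}.

It remains to prove that $\beta h=0$. By symmetry, $\beta h$ is a real form,
invariant in $\tau$ and $\psi$, with only $r$ and $\theta$ components. Let $\xi$
be a compactly supported smooth vector field of the same kind. Then
$\mathcal L_\xi g=k^\Omega$, where
\[
 |k-\mathcal L_\xi g_0|
 \le C\bigl(|h||\nabla\xi|+|\nabla h||\xi|+\e|\chi'||\xi|\bigr).
\]
Since $\nabla h$ is $O(\e)$ in $L^3\cap L^4$, \eqref{Hardy} gives
$\|k-\mathcal L_\xi g_0\|_2\le C\e\|\nabla\xi\|_2$. The Bianchi identity and the
equation for $\Phi$ show that $\Ein(g)-T$ is divergence-free for $g$. Integrating
\eqref{EL} with this $k$, we get $\int\langle\beta^*\beta h,k\rangle=0$. By
\eqref{Besse},
\[
 \int\langle\nabla\beta h,\nabla\xi\rangle
 =\int\langle\beta^*\beta h,\mathcal L_\xi g_0-k\rangle
 \le C\e\|\nabla\beta h\|_2\|\nabla\xi\|_2.
\]
As $\beta h\in H^3$, we may let $\xi$ tend to $\beta h$ in $H^1$. For $C\e<1$
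this gives $\beta h=0$.
\end{proof}

We now perform the substitution \eqref{Wick} on $\{r>1\}$ and call the result
$(g_\e,\Phi_\e)$. The components of $g$ do not depend on $\tau$ and $\psi$, and
$\Phi$ does not depend on $\tau$. The substitution is therefore a constant linear
transformation of the components, and it preserves the equations. The $\tau\psi$
component of $g$ is imaginary and the others are real, so $g_\e$ is real. It is
positive definite on the level sets of $t$, and $\det g_\e=-j^2$ in the
coordinates $(t,x)$. Thus $(g_\e,\Phi_\e)$ is a Lorentzian solution of
\eqref{EKG} satisfying (B1), with $\omega=\e$.

\begin{lemma}\label{horizon}
The solution satisfies \textnormal{(B2)} with $\kappa=1/2$. Moreover,
$A_H=4\pi+O(\e)$ and $J_H=O(\e)$.
\end{lemma}

\begin{proof}
Expand $g$ in powers of $z$ and $\bar z$ near $z=0$. Invariance under rotations
of $z$ gives
\[
 g=A\,dz\,d\bar z+B_1\bar z^2dz^2+B_2z^2d\bar z^2
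 +\bar z\,dz\,\vartheta_1+z\,d\bar z\,\vartheta_2+\gamma.
\]
Here $A,B_1,B_2$ are functions, $\vartheta_1,\vartheta_2$ are one-forms, and
$\gamma$ is a symmetric tensor on $S^2$, all depending analytically on
$z\bar z=r-1$. The same is true of $\Phi$. Under \eqref{Wick}, $z$ and $\bar z$
become
\[
 U=\sqrt{r-1}\,e^{-t/2},\qquad V=\sqrt{r-1}\,e^{t/2}.
\]
Hence $(g_\e,\Phi_\e)$ extends analytically to $\{|UV|<c\}\times S^2$ for some
$c>0$. The extended tensor is real, because it is real for $U,V>0$. It is
invariant under
\[
 \partial_t+\Omega\partial_\varphi=\tfrac12(V\partial_V-U\partial_U).
\]
It is nondegenerate near $U=V=0$, and by this invariance on the whole set if $c$
is small. The equations persist by analyticity. So $\{UV=0\}$ is a bifurcate
Killing horizon with $\kappa=1/2$.

The quantities $A_H$ and $J_H$ are integrals over $\{z=0\}$ of smooth functions
of the $1$-jet of $g$. For $g_0$ they equal $4\pi$ and $0$, and
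$\|h\|_{C^1}\le C\e$.
\end{proof}

\begin{lemma}\label{decay}
The solution satisfies \textnormal{(B3)}.
\end{lemma}

\begin{proof}
Here $\e$ is fixed. Since $h\in Y$ and $\Phi\in H^4$, Schauder estimates on unit
balls show that $h$, $\Phi$ and all their derivatives tend to zero at infinity.
By \eqref{untwist}, $\Phi$ solves a linear elliptic equation in $x$ whose
coefficients tend to those of $-\Delta_0+\mu^2-\e^2$. Test it with
$e^{2c\min\{r,n\}}\bar\Phi$, cut off to large $r$, where $0<c^2<\mu^2-\e^2$.
Letting $n\to\infty$ gives $e^{cr}\Phi\in L^2$. By interior estimates, all
derivatives of $\Phi$ decay exponentially.

For $r\ge3$, the metric $g_\e$ is obtained from $g_0+h$ by writing $i\,dt$ for
$d\tau$ and $\varphi$ for $\psi$. By \eqref{EL} and \eqref{struct}, the
components of $h$ in the coordinates $(\tau,x)$ satisfy
\begin{equation}\label{far}
 \Delta_0h=O(|h|+r^{-1})\partial^2h+O(|\partial h|+r^{-2})\partial h
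 +O(r^{-3})h+O(e^{-cr}),
\end{equation}
with the corresponding bounds for derivatives of the coefficients. Let
$h_s=h(s\,\cdot)$ on $\mathcal C=\{1/2<|x|<4\}$, so that $\|h_s\|_\infty\to0$ as
$s\to\infty$. For a cutoff $\zeta$ supported in $\mathcal C$, integration by
parts gives
\[
 \|\zeta\partial h_s\|_8^2
 \le C\|h_s\|_\infty\bigl(\|\zeta^2\partial^2h_s\|_4+\|h_s\|_\infty\bigr).
\]
The quadratic terms can therefore be absorbed in the $W^{2,4}$ estimate for
$\zeta^2h_s$. Hence $h_s$ is locally bounded in $C^{1,1/4}$. We may then regard
the rescaled system as a linear one, and interior estimates give
\begin{equation}\label{dyadic}
 \|h_s\|_{C^k(1\le|x|\le2)}\le C_k\bigl(\|h_s\|_{L^6(\mathcal C)}+s^{-1}\bigr).
\end{equation}
Since $h\in L^6$, it follows that $\partial^kh=O(r^{-1/2-k})$. Then
$\Delta_0h=O(r^{-3})$ by \eqref{far}, and comparison with $r^{-3/4}$ gives
$h=O(r^{-3/4})$. By \eqref{dyadic} and \eqref{far}, $\Delta_0h=O(r^{-7/2})$.
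Comparison with $r^{-1}-r^{-3/2}$ gives $h=O(r^{-1})$, and \eqref{dyadic} gives
$\partial^kh=O(r^{-1-k})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
By Lemmas~\ref{flow} and \ref{gauge}--\ref{decay}, $(g_\e,\Phi_\e)$ is a black
hole solution with the stated $\kappa$, $\omega$ and $\mu$. Since
$d_\e(v_\e)\to0$ and $\mathcal G_a$ is compact, the functions
$\e^{-1}v_\e(\e^{-2}\,\cdot)$ converge in $L^2(\R^3)$, along subsequences, to
elements of $\mathcal G_a$. As $j=1+O(\e)$, this proves the last assertion of
the theorem. It also shows that $\e^4\|v_\e\|_2^2\to a$.

We turn to \eqref{limits}. Equations \eqref{EKG} give
\[
 \Ric=df^2+f^2(m\,d\varphi-\e\,dt)^2+\tfrac12\mu^2f^2g_\e.
\]
Therefore $\Ric^t{}_t=(\frac12\mu^2-\e p)f^2$ and $\Ric^t{}_\varphi=mpf^2$, where
\[
 p=g_\e^{-1}(dt,m\,d\varphi-\e\,dt)=\e\chi\hat g^{\tau\tau}-im\hat g^{\tau\psi}.
\]
We have $f^2j=\e^2|v_\e|^2$, $\chi\hat g^{\tau\tau}=1+O(\e+1/r)$, and
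\[
 |m\hat g^{\tau\psi}v_\e|=|\hat g^{-1}(d\tau,dv_\e)|
 \le C\e F^{-1/2}|K||\nabla v_\e|.
\]
The function $F^{-1/2}$ is integrable on $\{r\le2\}$, where $K$, $v_\e$ and
$\nabla v_\e$ are bounded. On $\{r\ge2\}$ we use
$\|K\|_6\|v_\e\|_3\|\nabla v_\e\|_2\le C/\e$. Also
$\e^4\int|v_\e|^2/r\le C\e^2$ by \eqref{Hardy}. Consequently,
\[
 \e\int pf^2j=\e^4\|v_\e\|_2^2+O(\e)\to a,\qquad\mu^2\int f^2j\to a.
\]
Inserting these limits and Lemma~\ref{horizon} into \eqref{Komar}, we obtain
\[
 M_H\to\frac12,\qquad J_H\to0,\qquad M_\Phi\to\frac a{8\pi},\qquad
 \e J_\Phi\to\frac{ma}{8\pi}.
\]
Since $a/(8\pi)=q/(2(1-q))$, it follows that $M\to1/(2(1-q))$, and
\eqref{limits} is proved.
\end{proof}

\end{document}
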